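\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Rea}{\mathbb{R}}
\newcommand{\Nat}{\mathbb{N}}
\newcommand{\Int}{\mathbb{Z}}
\newcommand{\Rat}{\mathbb{Q}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Shadowing of boundary actions]{Shadowing of boundary actions of convergence groups and of lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{shadowing, convergence groups, hyperbolic groups, non-uniform lattices, flag manifolds, topological stability}
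\subjclass[2020]{37B65, 20F67, 22E40, 37C85}

\begin{document}
\begin{abstract}
We show that a convergence action has the shadowing property if and only if all its limit points are conical, and we determine which actions of lattices on flag manifolds have it. These include the actions of all irreducible lattices of higher rank, uniform or not. Such actions are therefore topologically stable, as conjectured by Connell, Islam, Nguyen and Spatzier.
\end{abstract}
\maketitle

\section{Introduction}

A dynamical system has the shadowing property if every sufficiently accurate approximate orbit is uniformly close to a genuine one. The notion comes from hyperbolic dynamics, and Osipov and Tikhomirov \cite{OsTi} extend it to actions of finitely generated groups. One of its main uses is to prove stability. Walters \cite{Walt} for homeomorphisms, and Chung and Lee \cite{ChLe} for group actions, show that an expansive system with shadowing is topologically stable.

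Doucha proves in \cite{Do} that the action of a hyperbolic group on its Gromov boundary has shadowing. This strengthens the stability theorem of Mann, Manning and Weisman \cite{MMW}. Such actions are the basic examples of convergence actions, and our first result finds the exact extent of Doucha's theorem in that class. It also makes the theorem quantitative.

\begin{theorem}\label{thm:conv}
A convergence action of a countable group on a compact metrizable space with at least three points has shadowing if and only if every limit point is conical. The action of a hyperbolic group on its boundary has Lipschitz shadowing with respect to every visual metric.
\end{theorem}

For instance, a Kleinian group has shadowing on the whole sphere precisely when it is convex cocompact. A non-elementary relatively hyperbolic group with an infinite peripheral subgroup never has shadowing on its Bowditch boundary. Together with the theorem of Bowditch \cite{Bow}, we obtain a converse to Doucha's theorem.

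\begin{corollary}
A minimal convergence action of $\Gamma$ on a perfect compact metrizable space has shadowing if and only if $\Gamma$ is hyperbolic and the action is conjugate to $\Gamma\curvearrowright\partial\Gamma$.
\end{corollary}

The other classical boundary actions are those of lattices on flag manifolds. For uniform lattices, Kapovich, Kim and Lee \cite{KKL} prove stability under Lipschitz perturbations, following ideas of Sullivan \cite{Sul}. Connell, Islam, Nguyen and Spatzier \cite{CINS} prove topological stability for uniform lattices and conjecture it for non-uniform ones. Kim \cite{Kim} derives the results of \cite{MMW} and \cite{CINS} from a single theorem, and Nguyen and Weisman \cite{NW} treat cocompact lattices of Euclidean buildings. For non-uniform lattices of higher rank, Brown, Rodriguez Hertz and Wang \cite{BRW} prove local rigidity among sufficiently smooth actions. As noted in \cite{NW}, no stability result was available for their perturbations by homeomorphisms.

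Theorem~\ref{thm:conv} shows that cusps destroy shadowing in rank one. Our main result says that this is the only obstruction.

\begin{theorem}\label{thm:main}
Let $G$ be a connected semisimple Lie group with finite center and no compact factors, $\Gamma\leq G$ a lattice and $Q\leq G$ a proper parabolic subgroup. The following are equivalent.
\begin{enumerate}
\item The action $\Gamma\curvearrowright G/Q$ has shadowing.
\item It is expansive and has Lipschitz shadowing with respect to a Riemannian metric.
\item $G$ has no simple factor $G'\not\subseteq Q$ of real rank one such that $\Gamma\cap G'$ is a non-uniform lattice in $G'$.
\end{enumerate}
\end{theorem}

Condition (3) holds for all uniform lattices and for all irreducible lattices in real rank at least two. An example is $\mathrm{SL}_n(\Int)\curvearrowright\Rea\mathrm{P}^{n-1}$ for $n\geq3$. The linear bounds in the two theorems have the optimal order, as one sees by displacing one point of a true orbit.

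Lattices are finitely generated, and a self-map of a closed manifold that is close to the identity is onto. So the theorem of Chung and Lee gives the following.

\begin{corollary}
Assume condition (3) of Theorem~\ref{thm:main} and let $\eps>0$. For every action $\alpha:\Gamma\to\mathrm{Homeo}(G/Q)$ sufficiently close to the standard one there is a continuous surjection $\varphi:G/Q\to G/Q$, $\eps$-close to the identity, such that $\varphi\circ\alpha(\gamma)=\gamma\circ\varphi$ for all $\gamma\in\Gamma$.
\end{corollary}

This proves the conjecture of \cite{CINS} for irreducible lattices of higher rank. In rank one the conclusion can fail, see the examples in \cite{MMW24}.\medskip

Section~\ref{sec:prelim} fixes the terminology. Section~\ref{sec:fields} treats cocompact actions, and in particular gives a short independent proof of Doucha's theorem. Theorem~\ref{thm:conv} is proved in Section~\ref{sec:conv}. Section~\ref{sec:horo} is the core of the paper and establishes shadowing on the complement of one horoball. From it we deduce Theorem~\ref{thm:main} in Section~\ref{sec:main}.

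\section{Preliminaries}\label{sec:prelim}
\subsection{Metric geometry}
We write $B(x,R)$ for closed balls. Let $X$ be the symmetric space of $G$, with the metric given by the Killing form and a base point $o$. On the visual boundary $\partial X$ we have the angles $\angle_x$, for $x\in X$, and the Tits angle $\angle=\sup_x\angle_x$. Every proper parabolic subgroup is the stabilizer of a point of $\partial X$, so we identify $G/Q$ with a $G$-orbit $\FF\subseteq\partial X$. For a vector $v$ tangent to $\FF$, let $|v|_x$ be its length when $\FF$ is viewed inside the unit sphere at $x$. Busemann functions are taken with arbitrary additive constants. The next two facts are standard, see \cite{BH,Eb,KL}.

\begin{fact}\label{fact:angles}
Let $r,r'$ be geodesic rays ending at $\eta,\eta'$.
\begin{enumerate}
\item For $z\in\partial X$, the angle $\angle_{r(t)}(\eta,z)$ is non-decreasing in $t$ and tends to $\angle(\eta,z)$.
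\item $d(r(t),r'(t))/t\to2\sin(\angle(\eta,\eta')/2)$.
\item A Busemann function $b$ centered at $\zeta$ is convex and $1$-Lipschitz, and $(b\circ r)'(t)=-\cos\angle_{r(t)}(\eta,\zeta)$.
\end{enumerate}
\end{fact}

\begin{fact}\label{fact:building}
If $X$ has rank at least two, then $(\partial X,\angle)$ is a thick spherical building and a complete $\mathrm{CAT}(1)$ space. Its apartments are the boundaries of maximal flats, and the following hold.
\begin{enumerate}
\item Any two (closed) chambers lie in an apartment. The stabilizer of a chamber acts transitively on the apartments containing it.
\item Each $G$-orbit meets each chamber exactly once, and $\angle$ takes finitely many values on a product of two orbits.
\item Local geodesics of length at most $\pi$ are geodesics. Each geodesic is a finite concatenation of segments lying in chambers. The chambers containing a given point cover a neighborhood of it.
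\item Each apartment contains an antipode of any given point, i.e.\ a point at distance $\pi$ from it.
\item The chambers opposite to a given one form an open dense subset of the manifold of chambers.
\end{enumerate}
\end{fact}

A Lipschitz function $\varphi$ on an interval is \emph{sinusoidal} if $\varphi''+\varphi=0$, and \emph{sine-concave} if $\varphi''+\varphi\leq0$ in the sense of distributions. As for concave functions, the maximum principle shows that $\varphi$ is sine-concave if and only if at each interior point $t$ we have
\begin{equation}\label{eq:mid}
\varphi(t+s)+\varphi(t-s)\leq2\varphi(t)\cos s\quad\text{for all sufficiently small }s>0.
\end{equation}
By the $\mathrm{CAT}(1)$ inequality, $\cos\angle(\cdot,z)$ is sine-concave along geodesics of $\partial X$.

\begin{lemma}\label{lem:sine}
Let $\varphi$ be sine-concave on $[0,l]$, where $l\leq\pi$.
\begin{enumerate}
\item If $l=\pi$, then $\varphi(0)+\varphi(\pi)\leq0$, with equality if and only if $\varphi$ is sinusoidal.
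\item If $\varphi(0)\geq0$, then $\varphi/\sin$ is non-increasing on $(0,l)$. If $\varphi(0)>0$, it is strictly decreasing.
\end{enumerate}
\end{lemma}
\begin{proof}
The function $\varphi'\sin-\varphi\cos=(\varphi/\sin)'\sin^2$ has derivative $(\varphi''+\varphi)\sin\leq0$. It starts at $-\varphi(0)$ and, if $l=\pi$, ends at $\varphi(\pi)$.
\end{proof}

\subsection{Dynamics of groups}
Let a countable group $\Gamma$ act by homeomorphisms on a compact metric space $(M,d)$.

\begin{definition}
Given a finite $S\subseteq\Gamma$, an \emph{$(S,\delta)$-pseudo-orbit} is a family $(p_g)_{g\in\Gamma}$ in $M$ with $d(sp_g,p_{sg})\leq\delta$ for all $s\in S$ and $g\in\Gamma$. It is \emph{$\eps$-shadowed} by $z$ if $d(gz,p_g)\leq\eps$ for all $g$.

The action has \emph{shadowing} if for each $\eps>0$ there are $S$ and $\delta>0$ such that all $(S,\delta)$-pseudo-orbits are $\eps$-shadowed. It has \emph{Lipschitz shadowing} if there are $S$ and $C$ such that for all small $\delta$, all $(S,\delta)$-pseudo-orbits are $C\delta$-shadowed. It is \emph{expansive} if $\inf_{p\neq q}\sup_gd(gp,gq)>0$.
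\end{definition}

\begin{definition}
Let $|M|\geq3$. A sequence $(g_n)$ in $\Gamma$ is \emph{collapsing}, with \emph{attracting point} $a$ and \emph{repelling point} $z$, if $g_n\to a$ locally uniformly on $M\setminus\{z\}$. Then $(g_n^{-1})$ is collapsing with $a$ and $z$ exchanged. The action is a \emph{convergence action} if every sequence of distinct elements has a collapsing subsequence. Its \emph{limit set} $\Lambda$ is the closed invariant set of all attracting points. A point $z$ is \emph{conical} if it is the repelling point of a collapsing sequence $(g_n)$ such that $g_nz$ does not tend to the attracting point.
\end{definition}

\begin{fact}[\cite{Bow,Tu94,Tu98}]\label{fact:conv}
Consider a convergence action of an infinite group $\Gamma$. If $|\Lambda|\geq3$, then every orbit in $\Lambda$ is infinite. If all limit points are conical, then $\Gamma$ is hyperbolic (two-ended if $|\Lambda|\leq2$), and there is an equivariant homeomorphism $\partial\Gamma\cong\Lambda$ under which the attracting point of a collapsing sequence is its limit in $\Gamma\cup\partial\Gamma$.
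\end{fact}

\section{Fields of boundary points}\label{sec:fields}

In this section $X$ is a geodesic metric space and $\FF$ is a set with complete metrics $d_x$, $x\in X$. We assume that there are $L\geq1$, $m,T\in\Nat$, $\delta_1>0$ and a map $\phi:X\times\FF\to X$ with $d(x,\phi(x,z))\leq T$, satisfying the following.
\begin{itemize}
\item[(A1)] $d_y\leq Ld_x$ if $d(x,y)\leq1$.
\item[(A2)] $d(\phi(x,z),\phi(y,p))\leq m$ if $d(x,y)\leq1$ and $d_x(z,p)\leq\delta_1$.
\item[(A3)] $d_{\phi(x,z)}(p,q)\geq2mL^md_x(p,q)$ if $d_x(z,p),d_x(z,q)\leq\delta_1$.
\end{itemize}
Condition (A3) is an expansion condition in the spirit of \cite{Sul,KKL}.

\begin{lemma}\label{lem:examples}
These assumptions hold in the following cases.
\begin{enumerate}
\item $X$ is the symmetric space of $G$, $\FF=G/Q$ and $d_x=\angle_x$.
\item $X$ is a Cayley graph of an infinite hyperbolic group, $\FF$ is its boundary with a visual metric $d_\partial$, and $d_x(p,q)$ is the maximum of $d_\partial(g^{-1}p,g^{-1}q)$ over the vertices $g$ with $d(x,g)<1$.
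\end{enumerate}
\end{lemma}
\begin{proof}
Let $\phi(x,z)$ be the point at distance $T$ from $x$ on a ray to $z$. We choose $L$ and $m$ first, then $T$, and then $\delta_1$.

(1) Compact subsets of $G$ act on $\FF$ by uniformly Lipschitz maps, which gives (A1). Put $m=2$. By homogeneity it suffices to check (A2) and (A3) for $x=o$ and one $z$, say the endpoint of the ray $\exp(tW)o$. The derivative of $\exp(-TW)$ at $z$ is diagonalizable with eigenvalues $e^{T\alpha(W)}$, where $\alpha$ runs over the roots with $\alpha(W)>0$. This gives (A3) for large $T$ and small $\delta_1$. For small $\delta_1$ we also have $d(\phi(x,z),\phi(x,p))\leq1$, while $d(\phi(x,p),\phi(y,p))\leq1$ by convexity of the distance between asymptotic rays.

(2) Up to a uniform factor, $d_x(p,q)$ equals $e^{-a(p|q)_x}$, where $a>0$ is fixed and $(p|q)_x$ is the Gromov product. This gives (A1). By thinness of triangles there is $m$, independent of $T$, such that $d(\phi(x,z),\phi(y,p))\leq m$ and $(p|q)_{\phi(x,z)}\leq(p|q)_x-T+m$ whenever $d(x,y)\leq1$ and $(z|p)_x,(z|q)_x\geq T$. Now take $T$ large and $\delta_1$ small.
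\end{proof}

\begin{definition}
A \emph{$\delta$-field} on $\Omega\subseteq X$ is a map $\xi:\Omega\to\FF$ such that $d_x(\xi(x),\xi(y))\leq\delta$ for all $x,y\in\Omega$ with $d(x,y)\leq1$. It is \emph{$\eps$-shadowed} by $z\in\FF$ if $d_x(\xi(x),z)\leq\eps$ for all $x\in\Omega$.
\end{definition}

If $x,y$ are joined by a path in $\Omega$ of length at most $n\in\Nat$, then (A1) gives
\begin{equation}\label{eq:chain}
d_x(\xi(x),\xi(y))\leq nL^n\delta.
\end{equation}
Set $D:=T+m$, $C_1:=DL^D$ and $\delta_0:=\delta_1/C_1$.

\begin{lemma}\label{lem:halve}
Let $\xi$ be a $\delta$-field on $\Omega$, where $\delta\leq\delta_0$. Then there is a $\delta/2$-field $\xi'$ on $\{x\colon B(x,D)\subseteq\Omega\}$ with $d_x(\xi(x),\xi'(x))\leq C_1\delta$.
\end{lemma}
\begin{proof}
Put $x':=\phi(x,\xi(x))$ and $\xi'(x):=\xi(x')$. Let $d(x,y)\leq1$. By \eqref{eq:chain}, both $\xi(x')$ and $\xi(y')$ are within $C_1\delta\leq\delta_1$ of $\xi(x)$ in the metric $d_x$. By (A2) we have $d(x',y')\leq m$, so $d_{x'}(\xi(x'),\xi(y'))\leq mL^m\delta$ by \eqref{eq:chain}. Now (A3) gives $d_x(\xi(x'),\xi(y'))\leq\delta/2$.
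\end{proof}

\begin{proposition}\label{prop:whole}
For $\delta\leq\delta_0$, every $\delta$-field on $X$ is $2C_1\delta$-shadowed.
\end{proposition}
\begin{proof}
Iterate Lemma~\ref{lem:halve}. The resulting fields converge pointwise to a $0$-field, which is constant, and the total displacement is at most $2C_1\delta$.
\end{proof}

Suppose now that $\Gamma$ acts properly by isometries on $X$, and acts on $\FF$ so that $d_{\gamma x}(\gamma p,\gamma q)=d_x(p,q)$. Fix $o\in X$, equip $\FF$ with $d_o$, and put
\[h(x):=d(x,\Gamma o),\qquad X_H:=\{h\leq H\},\qquad S_H:=\{s\in\Gamma\colon d(o,so)\leq2H+1\}.\]

\begin{lemma}\label{lem:translate}
For $H\in\Nat$, every $(S_H,\delta)$-pseudo-orbit yields an $L^H\delta$-field on $X_H$. If a point $\eps$-shadows this field on $\Gamma o$, then it $(\eps+\delta)$-shadows the pseudo-orbit.
\end{lemma}
\begin{proof}
For $x\in X_H$ choose a nearest orbit point $\gamma^{-1}o$ and put $\xi(x):=\gamma^{-1}p_\gamma$. If $d(\gamma^{-1}o,\beta^{-1}o)\leq2H+1$, then $s:=\gamma\beta^{-1}\in S_H$ and
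\[d_{\gamma^{-1}o}(\gamma^{-1}p_\gamma,\beta^{-1}p_\beta)=d_o(p_{s\beta},sp_\beta)\leq\delta.\]
Both assertions follow from this and (A1).
\end{proof}

If the action on $X$ is cocompact, then $X_H=X$ for large $H$. This proves the following.

\begin{corollary}\label{cor:cocompact}
The action of a hyperbolic group on its boundary and the action of a uniform lattice on $G/Q$ have Lipschitz shadowing.
\end{corollary}

\section{Shadowing of convergence actions}\label{sec:conv}

By Corollary~\ref{cor:cocompact}, only the equivalence in Theorem~\ref{thm:conv} remains. Actions of finite groups have empty limit set and have shadowing (take $S=\Gamma$). So let $\Gamma$ be infinite.

\begin{proposition}\label{prop:necessary}
If some limit point is not conical, then the action does not have shadowing.
\end{proposition}
\begin{proof}
Let $z$ be such a point, and let $(g_n)$ be collapsing with repelling point $z$ and attracting point $a$. Choose a non-conical $y\notin\{z,a\}$. Any point outside $\Lambda$ will do, and if $\Lambda=M$ we take $y$ in the infinite orbit of $z$. Along any collapsing sequence, the images of both $y$ and $z$ tend to the attracting point. Hence $d(gy,gz)\to0$ as $g\to\infty$.

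Put $\eps:=\frac13\min\{d(y,z),d(y,a)\}$, and let a finite symmetric $S$ and $\delta>0$ be given. Take a finite $F\ni1$ with $d(gy,gz)<\delta$ for $g\notin F$, and put $F':=F\cup SF$. The points $y_n:=g_n^{-1}y$ tend to $z$. Define
\[p_g:=gy\quad\text{for }g\in F',\qquad p_g:=gy_n\quad\text{for }g\notin F'.\]
For $s\in S$ we have $sp_g=p_{sg}$ unless exactly one of $g,sg$ lies in $F'$. There are finitely many such pairs $(s,g)$. For each of them $sg\notin F$, so
\[d(sp_g,p_{sg})=d(sgy,sgy_n)\longrightarrow d(sgy,sgz)<\delta.\]
For large $n$ we thus have an $(S,\delta)$-pseudo-orbit with $p_1=p_{g_n}=y$. If $w$ $\eps$-shadows it, then both $w$ and $g_nw$ lie in $B(y,\eps)$. This is impossible for large $n$, because $g_n\to a$ uniformly on $B(y,\eps)$.
\end{proof}

\begin{proposition}
If all limit points are conical, then the action has shadowing.
\end{proposition}
\begin{proof}
Identify $\Lambda$ with $\partial\Gamma$ by Fact~\ref{fact:conv} and fix a word length $|\cdot|$. By compactness there is $\eps_0>0$ such that the ends of any bi-infinite geodesic through $1$ are at distance at least $3\eps_0$ in $M$. Fix $\eps\leq\eps_0$.\smallskip

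\noindent\textbf{Claim.} \textit{For each compact $K\subseteq M\setminus\Lambda$ there is $k\geq1$ such that $\diam fB(gw,\eps)\leq\eps/2$ whenever $w\in K$, $|f|=k\leq|g|$ and $|fg|=|f|+|g|$.}\smallskip

Otherwise take counterexamples $w_k,f_k,g_k$ and pass to collapsing subsequences. The attracting point $p=\lim g_k$ of $(g_k)$ and the repelling point $q=\lim f_k^{-1}$ of $(f_k)$ are the ends of a geodesic through $1$, so $d(p,q)\geq3\eps$. Since $K$ misses $\Lambda$, we have $g_kw_k\to p$. The balls $B(g_kw_k,\eps)$ therefore stay away from $q$, and their images under $f_k$ shrink to a point. This proves the claim.\smallskip

By Corollary~\ref{cor:cocompact} there are $S'$ and $\delta'$ such that $(S',\delta')$-pseudo-orbits in $\Lambda$ are $\eps/2$-shadowed. Choose $\delta\leq\min\{\eps/2,\delta'/3\}$ so that elements of $S'$ map $\delta$-close points of $M$ to $\delta'/3$-close points. Apply the claim to $K:=\{w\colon d(w,\Lambda)\geq\delta\}$ and put $S:=S'\cup\{g\colon|g|\leq2k\}$.

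Let $(p_g)$ be an $(S,\delta)$-pseudo-orbit. If it avoids $K$, then nearest points of $\Lambda$ form an $(S',\delta')$-pseudo-orbit, and we are done. Otherwise, after translating the indices on the right, we may assume $w:=p_1\in K$. We show by induction that $d(p_g,gw)\leq\eps$ for all $g$. This is clear for $|g|\leq2k$. A longer element can be written as $fg$ with $f,g$ as in the claim, and then $d(p_{fg},fgw)\leq\delta+d(fp_g,fgw)\leq\eps$.
\end{proof}

\section{The complement of a horoball}\label{sec:horo}

In this section $X$ is a symmetric space of rank at least two, $\FF=G/Q$ and $d_x=\angle_x$. Given a Busemann function $b$ centered at $\zeta$, we divide $\partial X$ into
\[I:=\{\angle(\cdot,\zeta)<\pi/2\},\quad E:=\{\angle(\cdot,\zeta)=\pi/2\},\quad U:=\{\angle(\cdot,\zeta)>\pi/2\}.\]
By Fact~\ref{fact:angles}, $b$ grows linearly along every ray ending in $U$. We shall see that a field on $\{b\geq0\}$ defines a function on $U$ which is locally the Tits distance to a point of $\FF$. The geometry of the building then provides the shadowing point. In the first two subsections $\partial X$ carries the topology of the metric $\angle$.

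\subsection{Fields at infinity}
\begin{lemma}\label{lem:phase}
Let $r$ be a ray and let $z_n\in\FF$ be such that $\angle_{r(n)}(z_n,z_{n+1})\to0$ exponentially. Then there is $z\in\FF$ such that $\angle_{r(n)}(z_n,z)\to0$ exponentially.
\end{lemma}
\begin{proof}
We may write $r(t)=\exp(tW)o$. Put $a:=\exp(-W)$ and $p_n:=a^nz_n$, so that $ap_n$ and $p_{n+1}$ are exponentially close. It suffices to show that $p_n$ converges exponentially to a fixed point of $a$.

Embed $\FF$ equivariantly in the projective space of $V=\bigwedge^{\dim Q}\mathfrak g$. Let $V_1,\dots,V_k$ be the eigenspaces of $a$, with eigenvalues $\lambda_1>\dots>\lambda_k>0$, and choose an inner product making them orthogonal. Fix $j<k$ and let $\theta_n\in[0,\pi/2]$ be the angle between $p_n$ and $V_1\oplus\dots\oplus V_j$. Then
\[\theta_{n+1}\leq\psi(\theta_n)+\eps_n,\qquad\psi(\theta):=\arctan\big(\tfrac{\lambda_{j+1}}{\lambda_j}\tan\theta\big)\leq\theta,\]
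where $\eps_n\to0$ exponentially. If $\theta_n\to\pi/2$, then $\pi/2-\theta_n\leq\sum_{i\geq n}\eps_i$. Otherwise $\theta_n\leq\theta^*$ infinitely often, for some $\theta^*\in(0,\pi/2)$. On $[0,\theta^*]$ we have $\psi(\theta)\leq\nu\theta$ with $\nu<1$, so $\theta_n$ eventually stays in this interval and tends to $0$ exponentially.

Take the least $j$ for which the second alternative holds, or $j=k$ if there is none. Then $p_n$ approaches $\mathrm{P}(V_j)$ exponentially. Since $a$ fixes $\mathrm{P}(V_j)$ pointwise, $p_n$ and $p_{n+1}$ are exponentially close, and the lemma follows.
\end{proof}

\begin{proposition}\label{prop:rho}
Let $\xi$ be a $\delta$-field on $\{b\geq0\}$, where $\delta\leq\delta_0$. There is a function $\rho:U\to[0,\pi]$ with the following properties.
\begin{enumerate}
\item Each point of $U$ has a neighborhood on which $\rho=\angle(\cdot,z)$ for some $z\in\FF$.
\item If $b(x)\geq0$ and $\angle_x(\eta,\zeta)\geq\pi/2+\kappa$ with $\kappa>0$, then $\angle_x(\eta,\xi(x))\leq\rho(\eta)+C_\kappa\delta$, where $C_\kappa$ depends only on $\kappa$, $X$ and $\FF$.
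\item $\rho$ extends continuously to $U\cup E$.
\end{enumerate}
\end{proposition}
\begin{proof}
Iterating Lemma~\ref{lem:halve} gives $2^{-k}\delta$-fields $\xi_k$ on $\{b\geq kD\}$. Put $\hat\xi(x):=\xi_{\lfloor b(x)/D\rfloor}(x)$. For $x,y\in\{b\geq0\}$ with $d(x,y)\leq1$ we get
\begin{equation}\label{eq:decay}
\angle_x(\xi(x),\hat\xi(x))\leq2C_1\delta,\qquad\angle_x(\hat\xi(x),\hat\xi(y))\leq C_2\delta\,2^{-b(x)/D},
\end{equation}
where $C_2:=4(1+LC_1)$. For a ray $r$ ending at $\eta\in U$ we define
\[\rho(\eta):=\lim_{t\to\infty}\angle_{r(t)}(\eta,\hat\xi(r(t))).\]
The proof of (1) shows that the limit exists and is independent of $r$.\smallskip

(1) There is $c>0$ with $b(r(t))\geq2ct$ for large $t$. By \eqref{eq:decay} and Lemma~\ref{lem:phase}, there is $z\in\FF$ such that $\angle_{r(n)}(\hat\xi(r(n)),z)\to0$ exponentially. Let $0<\kappa\leq c$. For large $n$ we have $b\geq cn$ on $B(r(n),\kappa n)$. So for $y$ in this ball, (A1), \eqref{eq:chain} and \eqref{eq:decay} give
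\[\angle_y(\hat\xi(y),z)=O(nL^{\kappa n}e^{-c'n}),\]
with $c'>0$ independent of $\kappa$. Fix $\kappa$ so small that this tends to $0$. Any ray $r'$ ending at a point $\eta'$ with $\angle(\eta,\eta')<\kappa$ eventually stays in the union of these balls. Hence $\angle_{r'(t)}(\eta',\hat\xi(r'(t)))\to\angle(\eta',z)$ by Fact~\ref{fact:angles}.\smallskip

(2) On the ray $r$ from $x$ to $\eta$ we have $b(r(t))\geq t\sin\kappa$. By Fact~\ref{fact:angles}(1) and \eqref{eq:decay}, the quantity $\angle_{r(n)}(\eta,\hat\xi(r(n)))$ decreases by at most $C_2\delta\,2^{-n\sin\kappa/D}$ from $n$ to $n+1$. Sum over $n$ and use the first inequality in \eqref{eq:decay}.\smallskip

(3) Every $e\in E$ lies in the closure of $U$, and it suffices to show that $\rho$ has a limit at $e$. Suppose not. Choose $\theta$ strictly between the lower and the upper limit and outside the finite set $\{\angle(e,z)\colon z\in\FF\}$.

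For $x\in X$ let $x^+$ be the point at distance $1$ from $x$ on the ray to $e$. If $z\in\FF$ and $\angle_x(e,z)\geq\theta$, then $\angle_{x^+}(e,z)>\theta$. Indeed, otherwise the angle equals $\theta$ along $[x,x^+]$. Its cosine is real analytic along the ray, so we would get $\angle(e,z)=\theta$. As $\FF$ is compact and the stabilizer of $e$ is transitive on $X$, there is $\kappa\in(0,1)$ such that $\angle_x(e,z)\geq\theta$ implies $\angle_y(e,z)\geq\theta+\kappa$ for all $y\in B(x^+,\kappa)$.

Call $x$ \emph{wide} if $\angle_x(e,\hat\xi(x))\geq\theta$. By \eqref{eq:decay} there is $R\geq2$ such that
\begin{equation}\label{eq:wide}
\text{if $x$ is wide and $b(x)\geq R$, then all points of $B(x^+,\kappa)$ are wide.}
\end{equation}

Take a maximal flat whose boundary contains $e$ and $\zeta$, and a line in it ending at $e$. The union of all lines parallel to it is a totally geodesic submanifold $\Rea\times Y$. Its boundary contains all chambers through $e$, and hence a neighborhood of $e$. Since $\angle(e,\zeta)=\pi/2$, the restriction of $b$ is independent of the first coordinate and is a Busemann function of the Hadamard manifold $Y$. The set $Y_R:=Y\cap\{b\geq R\}$ is path connected, since the gradient flow of $b$ retracts $Y$ onto it.

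Choose $\eta,\eta'\in U\cap\partial(\Rea\times Y)$ within $\kappa$ of $e$ such that
\[\rho(\eta)-\angle(\eta,e)>\theta>\rho(\eta')+\angle(\eta',e).\]
Far along a ray to $\eta$ we find a wide point of $\Rea\times Y_R$. By \eqref{eq:wide}, wideness is preserved by the steps $(t,q)\mapsto(t+1,q')$ with $q,q'\in Y_R$ and $d(q,q')\leq\kappa$. Since $Y_R$ is connected, each line $\Rea\times\{q\}$ with $q\in Y_R$ contains a wide point. Take a ray to $\eta'$ inside $\Rea\times Y_R$, and translate it along $\Rea$ to a ray $r'$ starting at a wide point. The ray $r'$ and the $\Rea$-direction span a flat half-plane, so $d(r'(n+1),r'(n)^+)\leq\angle(\eta',e)\leq\kappa$. Thus all $r'(n)$ are wide. This gives $\rho(\eta')\geq\theta-\angle(\eta',e)$, a contradiction.
\end{proof}

\subsection{Local distance functions on the building}
\begin{proposition}\label{prop:building}
Let $\rho:U\cup E\to[0,\pi]$ be continuous and satisfy Proposition~\ref{prop:rho}(1). Then there is $z\in\FF$ such that $\rho\leq\angle(\cdot,z)$ on $U$.
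\end{proposition}
\begin{proof}
We extend $\rho$ to a $1$-Lipschitz function on $\partial X$ that vanishes at a point of $\FF$. Put $f:=\cos\rho$. We use three observations.
\begin{itemize}
\item[(a)] Along a geodesic with interior in $U$, the function $f$ is sine-concave. It is sinusoidal if the geodesic also lies in a chamber.
\item[(b)] A geodesic ending at a point of $U$ can be prolonged, as a local geodesic, so that $f$ is sinusoidal near that point.
\item[(c)] Suppose a geodesic starts in $E$, otherwise lies in $U$, and $f$ is sinusoidal along it. Then it extends to a geodesic of length $\pi$ with interior in $U$ along which $f$ is sinusoidal.
\end{itemize}
Observation (a) holds because $f$ is locally of the form $\cos\angle(\cdot,z)$. For (b), prolong inside an apartment containing this $z$ and a terminal subsegment. For (c), take a maximal extension along which $f$ is sinusoidal. By Lemma~\ref{lem:sine}(2) applied to $\cos\angle(\cdot,\zeta)$, it cannot leave $U$ before time $\pi$, so by (b) it reaches length $\pi$.\smallskip

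\noindent\textbf{First step: the extension.} Antipodes of points of $I$ lie in $U$, and antipodes of points of $E$ lie in $U\cup E$. For $y\in I$ define
\begin{equation}\label{eq:ext}
f(y):=\min\{-f(y^*)\colon y^*\text{ is an antipode of }y\},
\end{equation}
and put $\rho(y):=\arccos f(y)$. The minimum exists by Fact~\ref{fact:building}(2).

Formula \eqref{eq:ext} is also true for $y\in E$. Indeed, take a short segment in a chamber that leads from $y$ into $U$. For any antipode $y^*$, it extends to a geodesic from $y$ to $y^*$ in an apartment containing the chamber and $y^*$. The interior of this geodesic lies in $U$ by Lemma~\ref{lem:sine}(2). Hence $f(y)\leq-f(y^*)$ by (a) and Lemma~\ref{lem:sine}(1). By (c), equality holds for some $y^*$.\smallskip

\noindent\textbf{Second step: $\rho$ is $1$-Lipschitz on $\partial X$.} It suffices to check this on a segment $[y,y']$ that lies in a chamber and in one of the sets $U\cup E$ and $I\cup E$. In the first case, take an apartment containing the chamber and $\zeta$. It meets $U$ in an open hemisphere. There $\rho$ is locally $1$-Lipschitz, so it is $1$-Lipschitz on the closed hemisphere. In the second case, let $y^*$ attain the minimum in \eqref{eq:ext} and take an apartment containing the chamber and $y^*$. The segment antipodal to $[y,y']$ in this apartment lies in $U\cup E$. The first case and \eqref{eq:ext} give $\rho(y')\geq\rho(y)-\angle(y,y')$, and we conclude by symmetry.\smallskip

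\noindent\textbf{Third step: $f$ is sine-concave along each geodesic $c$ starting in $I$.} We check \eqref{eq:mid} at an interior point, which we parametrize as $c(0)$. If $c(0)\in U$, this is (a).

Let $c(0)\in E$. By Lemma~\ref{lem:sine}(2) we have $c(-s)\in I$ and $c(s)\in U$ for small $s>0$. By (a) and (c), a short segment $c|_{[0,s_0]}$ extends to a geodesic $c_+$ of length $\pi$ along which $f$ equals a sinusoidal function $\psi$. The point $c_+(\pi-s)$ is an antipode of $c(-s)$. So $f(c(-s))\leq-\psi(\pi-s)=\psi(-s)$, which gives \eqref{eq:mid}.

Finally let $y=c(0)\in I$, and let $y^*\in U$ attain the minimum in \eqref{eq:ext}. Let $c_\pm$ be geodesics from $y$ to $y^*$ with $c_\pm(s)=c(\pm s)$ for small $s$, and prolong them beyond $y^*$ as in (b). Since $c_\pm(\pi+s)$ is an antipode of $c(\pm s)$, we have
\[f(c(\pm s))\leq-f(c_\pm(\pi+s))=f(c_\pm(\pi-s))-2f(y^*)\cos s.\]
The point $c_+(\pi-s)$ is an antipode of $c_-(s)$, so its distance from $c_-(\pi-s)$ is at least $2s$. Thus $y^*$ is the midpoint of the two points $c_\pm(\pi-s)$, and (a) gives
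\[f(c_+(\pi-s))+f(c_-(\pi-s))\leq2f(y^*)\cos s.\]
Altogether $f(c(s))+f(c(-s))\leq-2f(y^*)\cos s=2f(y)\cos s$.\smallskip

\noindent\textbf{Fourth step: a zero of $\rho$.} Pick $y\in I$ in the interior of a chamber, an antipode $y^*$ with $f(y)=-f(y^*)$, and an apartment $\Sigma$ containing both. Near $y^*$ we have $\rho=\angle(\cdot,z)$ for some $z\in\FF$. The point $y^*$ is interior to a chamber. Moving $z$ by the stabilizer of this chamber, we may assume $z\in\Sigma$. Consider a half great circle of $\Sigma$ from $y$ through $z$ to $y^*$. By the third step and Lemma~\ref{lem:sine}(1), $f$ is sinusoidal along it. It agrees with $\cos\angle(\cdot,z)$ near $y^*$, hence along the whole half circle. Thus $\rho(z)=0$, and the second step finishes the proof.
\end{proof}

\subsection{Shadowing outside a horoball}
Call $\zeta\in\partial X$ \emph{irreducible} if a ray to $\zeta$ has non-constant projection to every irreducible factor of $X$. Any two non-zero vectors in a closed Weyl chamber of an irreducible root system have positive inner product. So if $\zeta$ is irreducible and $\sigma\ni\zeta$ is a chamber, then $\sigma\subseteq I$, and
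\begin{equation}\label{eq:opp}
\text{every chamber opposite to $\sigma$ is contained in $U$.}
\end{equation}

\begin{lemma}\label{lem:separate}
Let $\zeta$ be irreducible.
\begin{enumerate}
\item For distinct $z,z'\in\FF$ there is $\eta\in U$ with $\angle(\eta,z)<\angle(\eta,z')$.
\item For each non-zero $v\in T_z\FF$ there is a ray $r$ ending in $U$ with $|v|_{r(t)}\to\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $\OO_z$ be the set of chambers containing an antipode of $z$, or equivalently, opposite to some chamber containing $z$. It is an open orbit of the stabilizer $Q_z$ in the manifold of chambers. If $\eta$ is interior to a chamber $\tau$, then $\angle(\eta,\cdot)$ attains its maximum over $\FF$ at $z$ if and only if $\tau\in\OO_z$. It therefore suffices to find a chamber in $\OO_{z'}\setminus\OO_z$ that meets $U$.

In an apartment containing $z$ and $z'$, a chamber through the antipode of $z'$ belongs to $\OO_{z'}\setminus\OO_z$ by Fact~\ref{fact:building}(2). We start a gallery there. Fix a chamber $\tau_z\ni z$. As long as the current chamber is not opposite to $\tau_z$, it has a panel all of whose other chambers are farther from $\tau_z$. At most one of them is outside $\OO_{z'}$, so by thickness we can continue within $\OO_{z'}$. The gallery ends in $\OO_z$. Hence there are adjacent chambers $\tau\in\OO_{z'}\setminus\OO_z$ and $\tau'\in\OO_z$.

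These conditions persist when both chambers are moved by an element of $Q_z$ close to the identity. So by Fact~\ref{fact:building}(5) we may assume that $\tau'$ is opposite to $\sigma$. The common panel is non-empty because the rank is at least two, and it lies in $U$ by \eqref{eq:opp}.\smallskip

(2) Take an Iwasawa decomposition $G=NAK$ such that $K$ fixes $o$ and $z$ lies in the positive chamber. Let $\tau^-$ be the negative chamber. The Killing form $\langle\cdot,\cdot\rangle$ makes $T_z\FF=\mathfrak g/\mathfrak q_z$ dual to the nilradical $\mathfrak u$ of $\mathfrak q_z$. Since $\mathfrak n$ is generated by the simple root spaces, $\mathfrak u$ is the ideal of $\mathfrak n$ generated by the simple root spaces it contains. Hence there are a simple root $\alpha$ and $Y\in\mathfrak g_\alpha\subseteq\mathfrak u$ such that $\langle v,\Ad(n)Y\rangle\neq0$ on a non-empty open set of $n\in N$. Choose $n$ in this set so that $n\tau^-$ is opposite to $\sigma$.

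The wall $\alpha=0$ meets $\tau^-$. So by \eqref{eq:opp} there is a unit vector $W\in\mathfrak a$ with $\alpha(W)>0$ such that $r(t):=n\exp(tW)o$ ends in $U$. Now $|v|_{r(t)}=|\Ad(n\exp tW)^{-1}v|_o$, and the pairing of the latter vector with $Y$ equals $e^{t\alpha(W)}\langle v,\Ad(n)Y\rangle$.
\end{proof}

From now on, convergence in $\partial X$ refers to the visual topology.

\begin{proposition}\label{prop:horo}
Let $Z\subseteq\partial X$ be a compact $G$-invariant set of irreducible points. For every $\eps>0$ there is $\delta>0$ such that for each Busemann function $b$ centered in $Z$, every $\delta$-field on $\{b\geq0\}$ is $\eps$-shadowed.
\end{proposition}
\begin{proof}
Otherwise there are $\delta_n$-fields $\xi_n$ on $\{b_n\geq0\}$ that are not $\eps$-shadowed, where $\delta_n\to0$ and $b_n$ is centered at $\zeta_n\in Z$. Propositions~\ref{prop:rho} and~\ref{prop:building} give $z_n\in\FF$ such that
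\begin{equation}\label{eq:key}
\angle_x(\eta,\xi_n(x))\leq\angle(\eta,z_n)+C_\kappa\delta_n
\end{equation}
whenever $b_n(x)\geq0$ and $\angle_x(\eta,\zeta_n)\geq\pi/2+\kappa$. Since $z_n$ does not $\eps$-shadow $\xi_n$, after translating by $G$ we may assume $b_n(o)\geq0$ and $\angle_o(\xi_n(o),z_n)>\eps$. Pass to a subsequence with $\zeta_n\to\zeta$, $z_n\to z$ and $\xi_n(o)\to z'\neq z$. Then $b_n-b_n(o)$ converges to a Busemann function $b$ centered at $\zeta$.

Take $\eta$ from Lemma~\ref{lem:separate}(1). A point $x$ far along a ray to $\eta$ satisfies
\[b(x)>0,\qquad\angle_x(\eta,\zeta)>\pi/2,\qquad\angle_x(\eta,z')>\angle(\eta,z).\]
The set $\{b>0\}$ is connected and has $o$ in its closure. So some fixed finite chain from $o$ to $x$, with steps at most $1$, lies in $\{b_n\geq0\}$ for all large $n$. It follows that $\xi_n(x)\to z'$. Write $z_n=g_nz$ with $g_n\to1$ in $G$, and apply \eqref{eq:key} to $x$ and $g_n\eta$, with $\kappa$ independent of $n$. Since $\angle(g_n\eta,z_n)=\angle(\eta,z)$, in the limit we get $\angle_x(\eta,z')\leq\angle(\eta,z)$, a contradiction.
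\end{proof}

\section{Shadowing of $\Gamma\curvearrowright G/Q$}\label{sec:main}

We now prove Theorem~\ref{thm:main}. A pseudo-orbit gives a field on a thick part $X_H$. For large $H$, this set looks near its boundary like the complement of a horoball. Proposition~\ref{prop:horo} then lets us push the field one unit further into the cusps without loss of accuracy. Repeating this, we obtain a field on all of $X$, to which Proposition~\ref{prop:whole} applies.

Until the last proof, $\Gamma$ is an irreducible non-uniform lattice and $X$ has rank at least two. The first lemma is a consequence of classical reduction theory. For closely related distance estimates see \cite{Leu}.

\begin{lemma}\label{lem:cusp}
There are $C\geq0$ and a compact $G$-invariant set $Z$ of irreducible points with the following property. Let $H_n\to\infty$ and let $g_n\in G$ satisfy $g_no\in X_{H_n+1}$. Then a subsequence of $u_n:=H_n-h\circ g_n$ converges locally uniformly to a function $u$ with $b-C\leq u\leq b+C$, where $b$ is either a Busemann function centered in $Z$ or the constant $+\infty$.
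\end{lemma}
\begin{proof}
We may assume that $G$ is adjoint. By the Margulis arithmeticity theorem \cite{Mar}, $G=\mathbf G(\Rea)^\circ$ for a $\Rat$-simple group $\mathbf G$, and $\Gamma\leq\mathbf G(\Rat)$ is arithmetic. Let $P=N_PA_PM_P$ be the rational Langlands decomposition, with respect to $o$, of a minimal $\Rat$-parabolic subgroup. Let $\mathfrak a_P^+$ be the closed positive chamber, and define the Lipschitz map $\pr:X\to\mathfrak a_P$ by $\pr(nam\,o)=\log a$. We use the following facts, see \cite{Bor} and \cite[III.1, III.2]{BJ}.
\begin{itemize}
\item[(R1)] There are finitely many such $P$ such that every $\Gamma$-orbit in $X$ contains a point which one of the corresponding maps $\pr$ sends into a fixed bounded neighborhood of $\mathfrak a_P^+$.
\item[(R2)] $\Gamma\cap N_PM_P$ is cocompact in $N_PM_P$.
\item[(R3)] For a unit vector $W\in\mathfrak a_P^+$, the function $-\langle W,\pr(\cdot)\rangle$ is a Busemann function of the ray $\exp(tW)o$.
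\item[(R4)] The cone $\mathfrak a_P^+$ is spanned by a basis $(W_j)$ such that $\|g^{-1}v_j\|=e^{-\langle W_j,\pr(go)\rangle}$ for all $g\in G$, where $v_j$ is a rational vector in a $\Rat$-representation of $\mathbf G$.
\end{itemize}
In (R4), $v_j$ spans the top exterior power of the nilradical of the $j$-th maximal $\Rat$-parabolic subalgebra containing that of $P$.

The group $\mathbf G$ is the restriction of scalars of an absolutely simple group, so its $\Rat$-split tori are embedded diagonally in the simple factors of $G$. Since $A_P$ is conjugate into such a torus, the endpoints of the rays in (R3) are irreducible. Let $Z$ be the union of their $G$-orbits, for the finitely many $P$ from (R1).

The orbit $\Gamma v_j$ lies in a lattice, so by (R4) the numbers $\langle W_j,\pr(\gamma o)\rangle$, $\gamma\in\Gamma$, are bounded above. Together with (R3) and (R2), this gives a constant $C$ such that
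\begin{equation}\label{eq:height}
\langle W,\pr(x)\rangle-C\leq h(x)\leq|\pr(x)|+C
\end{equation}
for all $x\in X$ and all unit vectors $W\in\mathfrak a_P^+$.

The functions $u_n$ are $1$-Lipschitz and $u_n(o)\geq-1$. So a subsequence converges either to $+\infty$, in which case we are done, or to a finite function $u$. In the second case $h(g_no)\to\infty$. Multiplying $g_n$ on the left by elements of $\Gamma$ does not change $u_n$. So by (R1) and \eqref{eq:height} we may assume that, for a fixed $P$, we have $\pr(g_no)=t_nW'_n+O(1)$ with unit vectors $W'_n\in\mathfrak a_P^+$ and $t_n\to\infty$. Then $|\pr(g_ny)|-\langle W'_n,\pr(g_ny)\rangle\to0$ for each $y\in X$. By \eqref{eq:height}, the Busemann functions $b_n:=H_n-\langle W'_n,\pr\circ g_n\rangle$ satisfy $\limsup|u_n(y)-b_n(y)|\leq C$. A subsequence of them converges to the required $b$.
\end{proof}

Put $C':=2C+1$, and let $\theta_0>0$ be the least Tits angle between distinct points of $\FF$.

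\begin{lemma}\label{lem:push}
For each $\eps\in(0,\theta_0/2)$ there are $\delta\in(0,\eps]$ and $H_0$ such that for $H\geq H_0$ the following holds. For every $\delta$-field $\xi$ on $X_H$ there is a $\delta$-field $\xi'$ on $X_{H+1}$ with $\angle_x(\xi(x),\xi'(x))\leq\eps$ for all $x\in X_{H-C'}$.
\end{lemma}
\begin{proof}
By Propositions~\ref{prop:whole} and~\ref{prop:horo}, choose $\delta\leq\eps/3$ so that $\delta$-fields on $X$, and on complements of open horoballs centered in $Z$, are $\eps/3$-shadowed. Write $B_H(x,R):=B(x,R)\cap X_{H-C'}$.\smallskip

\noindent\textbf{Claim 1.} \textit{There is $R$ such that for $H\geq R$, $x\in X_{H+1}$ and $z,z'\in\FF$, if $\angle_y(z,z')\leq2\eps$ for all $y\in B_H(x,R)$, then $\angle_x(z,z')\leq\delta$.}\smallskip

Otherwise take counterexamples with $R_n,H_n\to\infty$ and $x_n=g_no$. Translate them by $g_n^{-1}$ and apply Lemma~\ref{lem:cusp}. In the limit we get distinct $z,z'\in\FF$ with $\angle_y(z,z')\leq2\eps<\theta_0$ whenever $b(y)>C+C'$. On a maximal flat whose boundary contains $z$ and $z'$ we have $\angle_y(z,z')\geq\theta_0$. But $b$ is not bounded above on this flat, by Fact~\ref{fact:building}(4). This is a contradiction.\smallskip

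\noindent\textbf{Claim 2.} \textit{For all large $H$ and all $x\in X_{H+1}$, the restriction of any $\delta$-field on $X_H$ to $B_H(x,R+1)$ is $\eps$-shadowed.}\smallskip

Otherwise, translating counterexamples as before, we get $\delta$-fields $\xi_n$ on $\{u_n\geq0\}$ that are not $\eps$-shadowed on $B(o,R+1)\cap\{u_n\geq C'\}$. Their pointwise limit along a non-principal ultrafilter is a $\delta$-field $\xi_\infty$ on $\{b\geq C+1\}$. It is $\eps/3$-shadowed by some $z$. Choose $y_n\in B(o,R+1)$ with $u_n(y_n)\geq C'$ and $\angle_{y_n}(\xi_n(y_n),z)>\eps$, and let $y$ be their limit along the ultrafilter. Then $b(y)\geq C+1$. Comparing $\xi_n(y_n)$ with $\xi_n(y)$ gives
\[\eps\leq\delta+\angle_y(\xi_\infty(y),z)\leq2\eps/3,\]
which is absurd.\smallskip

For $x\in X_{H+1}$ let $\xi'(x)$ be a point that $\eps$-shadows $\xi$ on $B_H(x,R+1)$. If $d(x,x')\leq1$, then both $\xi'(x)$ and $\xi'(x')$ $\eps$-shadow $\xi$ on $B_H(x,R)$. So $\xi'$ is a $\delta$-field by Claim~1. Finally, $x\in B_H(x,R+1)$ whenever $x\in X_{H-C'}$.
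\end{proof}

\begin{proposition}\label{prop:irreducible}
The action $\Gamma\curvearrowright\FF$ has shadowing, and
\begin{equation}\label{eq:unbounded}
\sup_{\gamma\in\Gamma}|\gamma v|_o=\infty\quad\text{for every non-zero vector $v$ tangent to $\FF$.}
\end{equation}
\end{proposition}
\begin{proof}
Let $0<\eps<\frac12\min\{\theta_0,\delta_0\}$. Take $\delta$ and an integer $H_0\geq C'+2$ as in Lemma~\ref{lem:push}. By Lemma~\ref{lem:translate}, an $(S_{H_0},L^{-H_0}\delta)$-pseudo-orbit yields a $\delta$-field $\xi_0$ on $X_{H_0}$. Lemma~\ref{lem:push} gives successive $\delta$-fields $\xi_j$ on $X_{H_0+j}$ with $\angle_x(\xi_j(x),\xi_{j+1}(x))\leq\eps$ on $X_{j+2}$. Define
\[\xi(x):=\xi_{\lfloor h(x)\rfloor}(x),\qquad x\in X.\]
Let $d(x,y)\leq1$, $i=\lfloor h(x)\rfloor$ and $j=\lfloor h(y)\rfloor$. Then $|i-j|\leq1$ and $x,y\in X_{\min\{i,j\}+2}$, so
\[\angle_x(\xi(x),\xi(y))\leq\angle_x(\xi_i(x),\xi_j(x))+\angle_x(\xi_j(x),\xi_j(y))\leq2\eps.\]
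By Proposition~\ref{prop:whole}, $\xi$ is $4C_1\eps$-shadowed. Since $\xi=\xi_0$ on $\Gamma o$, the pseudo-orbit is $(4C_1+1)\eps$-shadowed.

Next, there is $H$ such that for every $x\in X_H$ and $v\neq0$, some $y\in X_H$ satisfies $|v|_y>2|v|_x$. Otherwise Lemma~\ref{lem:cusp} would give, in the limit, a non-zero $v$ with $|v|_y$ bounded on $\{b>C\}$. This contradicts Lemma~\ref{lem:separate}(2), where we take any irreducible $\zeta$ if $b=+\infty$. Iterating, we see that $|v|_y$ is unbounded on $X_H$, and hence on $\Gamma o$. This is \eqref{eq:unbounded}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \cite[Theorem 5.22]{Rag}, $G$ is an almost direct product of connected normal subgroups $G_i$ such that each $\Gamma_i:=\Gamma\cap G_i$ is an irreducible lattice in $G_i$ and $\prod_i\Gamma_i$ has finite index in $\Gamma$. Accordingly $\FF=\prod_i\FF_i$ as a $\Gamma$-space, where $\FF_i=G_i/(Q\cap G_i)$. We discard the factors $\FF_i$ that are points. The implication (2)$\Rightarrow$(1) is trivial.\smallskip

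(1)$\Rightarrow$(3). If (3) fails, then $\Gamma$ acts on some $\FF_i$ through a non-uniform lattice of rank one. This lattice acts as a convergence group with a parabolic fixed point, which is a non-conical limit point. Pull the pseudo-orbits given by Proposition~\ref{prop:necessary} back to $\Gamma$, and complete them by true orbits in the other factors. They show that (1) fails.\smallskip

(3)$\Rightarrow$(2). Each $\Gamma_i\curvearrowright\FF_i$ has shadowing and satisfies \eqref{eq:unbounded}. For non-uniform $\Gamma_i$ this is Proposition~\ref{prop:irreducible}. For uniform $\Gamma_i$ it follows from Corollary~\ref{cor:cocompact} and from the fact, seen in the proof of Lemma~\ref{lem:examples}, that $|v|_x\to\infty$ along a ray to the foot point of $v$. Hence $\Gamma\curvearrowright\FF$ satisfies \eqref{eq:unbounded} as well.

Property \eqref{eq:unbounded} yields a finite $S'\subseteq\Gamma$ and $\eps'>0$ such that
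\begin{equation}\label{eq:double}
\angle_o(p,q)\leq\eps'\quad\Longrightarrow\quad\max_{s\in S'}\angle_o(sp,sq)\geq2\angle_o(p,q).
\end{equation}
Indeed, otherwise a limit direction $v\neq0$ of counterexamples would satisfy $|\gamma v|_o\leq2|v|_o$ for all $\gamma$. In particular $\Gamma\curvearrowright\FF$ is expansive, and for the same reason so is each $\Gamma_i\curvearrowright\FF_i$.

We pass from the normal subgroup $\Gamma_i$ to $\Gamma$ by an argument from \cite{OsTi}. Let $(p_\gamma)$ be a sufficiently accurate pseudo-orbit of $\Gamma$ in $\FF_i$. For each $\gamma$, the family $(p_{\beta\gamma})_{\beta\in\Gamma_i}$ is $\eps$-shadowed by some $z_\gamma$. Let $s$ belong to a fixed finite symmetric generating set of $\Gamma$. Uniformly in $\beta\in\Gamma_i$ and $\gamma$, the point $\beta sz_\gamma=s(s^{-1}\beta s)z_\gamma$ is close to $sp_{s^{-1}\beta s\gamma}$, hence to $p_{\beta s\gamma}$, hence to $\beta z_{s\gamma}$. For small $\eps$, expansivity gives $sz_\gamma=z_{s\gamma}$. Thus $z_1$ $\eps$-shadows $(p_\gamma)$. So $\Gamma$ has shadowing on each $\FF_i$, and therefore on $\FF$.

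Finally, choose a finite $S\supseteq S'$ so that for small $\delta$ every $(S,\delta)$-pseudo-orbit $(p_\gamma)$ in $\FF$ is $\eps'$-shadowed by some $z$. Put $\Delta:=\sup_\gamma\angle_o(\gamma z,p_\gamma)$. By \eqref{eq:double}, for each $\gamma$ there is $s\in S'$ with
\[2\angle_o(\gamma z,p_\gamma)\leq\angle_o(s\gamma z,sp_\gamma)\leq\Delta+\delta.\]
Hence $\Delta\leq\delta$. As $\angle_o$ is bi-Lipschitz to any Riemannian metric on $\FF$, this proves (2).
\end{proof}

\end{document}
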